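\documentclass[leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{de}[thm]{Definition}
\newenvironment{pf}[1][Proof]{\par\noindent{\bf #1:} }{\hfill$\Box$\par\medskip}
\newcommand{\step}[1]{\par\smallskip\noindent{\it #1}\ }
\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cX}{{\cal X}}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}
\title{\bf Lagrangian torus fibration of maximally degenerate Calabi-Yau manifolds and mirror symmetry in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
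\maketitle
\tableofcontents

\section{Introduction}

This paper constructs a Lagrangian torus fibration on every Calabi-Yau manifold that admits a polarized maximal degeneration. The fibration is defined on the whole manifold and its singular locus has codimension 2. The dimension is arbitrary and there is no toric hypothesis. For hypersurfaces in toric varieties we also prove, in every dimension, that the two members of a Batyrev mirror pair carry dual fibrations.

The problem comes from the conjecture of Strominger, Yau and Zaslow \cite{SYZ}, according to which mirror Calabi-Yau manifolds carry dual special Lagrangian torus fibrations. Its symplectic version keeps the Lagrangian condition and drops the special one. Ruan \cite{R} treated this version by gradient flow for three dimensional hypersurfaces in toric varieties, where the mirror is given by Batyrev's construction \cite{Bat}. His fibrations have base $S^3$ and a graph as singular locus.

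Topological fibrations were constructed by Zharkov \cite{Z} and Gross \cite{Gr}. Haase and Zharkov \cite{HZ} described the expected base and monodromy for toric hypersurfaces of any dimension. Casta\~no-Bernard and Matessi \cite{CBM} glued Lagrangian fibrations on six-manifolds from local models, with singular locus thickened near the negative vertices. Evans and Mauri \cite{EM} removed this thickening in the local model by means of the Liouville flow. Mak, Matessi, Ruddat and Zharkov \cite{MMRZ} have announced Lagrangian fibrations on Calabi-Yau hypersurfaces in toric Fano manifolds.

For a general maximal degeneration, the known results concern only part of the manifold. Fern\'andez de Bobadilla and Pe{\l}ka \cite{FP} fibre a large region by Lagrangian tori. Li \cite{Li}, using the bases of Blum and Liu \cite{BL}, fibres a region of almost full volume by special Lagrangian tori. To our knowledge no fibration of the whole manifold was known in this generality, even in dimension 3.

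To state the results we need to say what is required of a singular fibre. We call a closed subset of a symplectic $2n$-manifold {\bf isotropic} if it is a countable union of compact sets $A$ such that, at each point of $A$, the tangent cone of $A$ spans an isotropic subspace. Such a set is countably $n$-rectifiable \cite[3.3.5]{Fed}, so its dimension is at most $n$. By Baire's theorem, every $C^1$ submanifold contained in it is isotropic. Maximal degenerations are recalled in section 2.

\begin{thm}\label{main}
Let $X$ be a fibre of a maximal degeneration of $n$-dimensional Calabi-Yau manifolds with polarization $L$, and give $X$ any K\"ahler form in $c_1(L)$. There are a finite $n$-dimensional $\Delta$-complex $B$, with $(n-2)$-skeleton $\Gamma$, and a continuous surjection $f:X\to B$ with connected fibres, such that:

(i) $B\setminus\Gamma$ is a connected orientable manifold, dense in $B$. Over it $f$ is a smooth bundle of Lagrangian tori of Maslov class zero.

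(ii) Every fibre over $\Gamma$ is isotropic and has dimension $n$.

(iii) If $n=3$, then $B$ is a closed 3-manifold and $\Gamma$ is a graph. If moreover $X$ is simply connected, then $B\cong S^3$.
\end{thm}

\begin{thm}\label{dual}
Let $X,Y$ be a Batyrev mirror pair of smooth $n$-dimensional hypersurfaces as in section 6, polarized by arbitrary ample polytopes $P,P^\vee$. There are continuous surjections with connected isotropic fibres
\[
f:X\to\partial P,\qquad f^\vee:Y\to\partial P^\vee,
\]
which are smooth Lagrangian torus bundles exactly off subcomplexes $D,D^\vee$ of codimension 2. There is a homeomorphism $\phi:\partial P^\vee\to\partial P$ with $\phi(D^\vee)=D$, under which the local systems $H_1(Y_b,\Z)$ and $H_1(X_{\phi(b)},\Z)$ are dual.
\end{thm}

Section 2 collects the birational geometry we need. In section 3 we show that every maximal degeneration can be arranged so that its limit is a union of toric varieties. This is a weak form of the toric degenerations of Gross and Siebert \cite{GS}. In section 4 we deduce that a nearby fibre has sections of a power of $L$ which behave like monomials, and we use them to define $B$.

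A regularized maximum of these sections gives a semipositive form that degenerates over the lower dimensional simplices of $B$. In section 5 we run Moser's flow from a symplectic form to this degenerate form, and obtain $f$ in the limit. Theorem \ref{dual} is proved in section 6. Section 7 says which parts of the SYZ conjecture are not covered.

\medskip\noindent{\bf Note:} Several ideas come from earlier work. Multigraded Rees algebras of log canonical places are used in \cite{Xu,BL}. Taking Liouville skeleta as singular fibres is the idea of \cite{EM}. Flattening the K\"ahler potential before applying a Liouville flow is part of the strategy of \cite{MMRZ}, which we know only from its announcement. The sphere and the local systems in Theorem \ref{dual} are those of \cite{R,HZ}.

\section{Background in birational geometry}

All varieties are complex, and $Z^\nu$ denotes the normalization of $Z$.

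\subsection{Crepant forms}

A rational top form $\Theta$ on a normal variety $U$ is {\bf crepant} if $\Delta=-\dv\Theta$ is effective and $\ord_E\Theta\geq-1$ for every prime divisor $E$ over $U$. Thus $(U,\Delta)$ is log canonical and $K_U+\Delta=0$. A {\bf pole} of $\Theta$ is a positive rational multiple of a valuation $\ord_E$ with $\ord_E\Theta=-1$. The centres of poles are the {\bf lc centres}. We use the following known facts.

\begin{itemize}
\item[(F1)] If $U$ is affine and $v_1,\dots,v_p$ are poles, then the algebra $\bigoplus_{m\geq0}\{f\in\cO(U):\min_av_a(f)\geq m\}$ is finitely generated. To see this, extract the poles on a ${\bf Q}$-factorial dlt modification and lower their coefficients slightly. The resulting pair has a good minimal model over $U$ by \cite[Theorem 1.1]{Bir} or \cite[Theorem 1.6]{HX}.
\item[(F2)] An intersection of lc centres is a union of lc centres. An lc centre is normal at every point that lies in no smaller lc centre \cite[Theorem 9.1]{Fu1}.
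\item[(F3)] Suppose $\Delta=\sum_{i=0}^N\dv s_i$ for regular functions $s_i$. Then every component $Z$ of $\{s_0=\dots=s_N=0\}$ has codimension $N+1$. At its generic point $U$ is smooth and the $s_i$ are coordinates. See \cite[Proposition 34]{dFKX} and \cite[Theorem 4.54]{Ko2}.
\item[(F4)] Let $Z$ be a stratum of $\Delta$ at whose generic point $(U,\Delta)$ has simple normal crossings. The iterated residue $\Theta_Z$ is crepant on $Z^\nu$. If $E$ is an effective Cartier divisor supported in $\Delta$ and not containing $Z$, every component of $E|_{Z^\nu}$ is a pole of $\Theta_Z$. This is adjunction to a divisor \cite[\S4.1]{Ko1}, repeated.
\item[(F5)] If a torus acts on $U$ preserving $\Theta$, all poles are invariant, and crepancy can be tested on invariant divisors. The $\C^*$-invariant valuations of a field $k(s)$ are given by $v(\sum f_as^a)=\min(v(f_a)+a\,v(s))$. The log discrepancy of such a $v$ for $\Theta\wedge\dlog s$ equals that of $v|_k$ for $\Theta$.
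\end{itemize}

\begin{lm}\label{lift}
In (F3) let $U$ be affine, and let $u$ be an integer valued pole of $\Theta_Z$ on $Z^\nu$. For every large integer $M$ there is an integer valued pole $v_M$ of $\Theta$, centred on the image of the centre of $u$, with
\[
v_M(s_i)=M\quad(0\leq i\leq N),\qquad v_M(f)\leq u(f|_Z)\quad(f\in\cO(U)).
\]
For a fixed $f$ with $f|_Z\neq0$, equality holds when $M$ is large.
\end{lm}
\begin{pf}
Take a log resolution which is an isomorphism at the generic point of $Z$, and such that $u=c\ord_G$ for a divisor $G$ on the strict transform of $Z$. Then $G$ is cut out by one further pole $\{x=0\}$. At the generic point of $G$ there are coordinates $x,y_0,\dots,y_N$ with $s_i={\rm unit}\cdot y_ix^{e_i}$. Let $v_M$ be the monomial valuation with $v_M(x)=c$ and $v_M(y_i)=M-ce_i$. The terms of $f$ that involve no $y_i$ compute $u(f|_Z)$. The values of all other terms tend to infinity with $M$.
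\end{pf}

\subsection{Maximal degenerations}

Let $C$ be a smooth affine curve and $t$ a function with $\dv t=[0]$. Let $\cX^*\to C\setminus\{0\}$ be a smooth projective family with connected $n$-dimensional fibres $X_t$, a relatively ample bundle $L$, and a nowhere vanishing relative $n$-form $\Omega$. It is a {\bf maximal degeneration} if its essential skeleton has dimension $n$. This holds when the monodromy on $H^n(X_t)$ has a Jordan block of size $n+1$ \cite{NX}.

By Moser's argument all fibres, with any K\"ahler forms in $c_1(L)$, are symplectomorphic. So it is enough to treat one fibre. We may also shrink $C$, make a finite base change, and replace $L$ by a power.

After doing so, and multiplying $\Omega$ by a power of $t$, the family has a normal projective model $\cX\to C$ on which $L$ is ample and $\Theta_\cX=\Omega\wedge\dlog t$ is crepant with divisor $-\dv t$. Indeed, take a semistable minimal model \cite{Fu2}. Then pass to the log canonical model \cite{BCHM} of a small multiple of the closure of a general member of $|L|$.

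The essential skeleton has pure dimension \cite[\S4]{NX}. Maximality will be used in the following form.
\begin{itemize}
\item[(F6)] On a simple normal crossing model of $\cX^*$, every component of the central fibre which is a pole of $\Theta_\cX$ passes through a point where $n+1$ such components meet.
\end{itemize}

Put $R=\bigoplus_{k\geq0}H^0(\cX,L^k)$. Let $\Theta$ be the product of $\Theta_\cX$ with the logarithmic differential of the cone coordinate. By (F5), $\Theta$ is crepant on $\Spec R$, with divisor $-\dv t$.

\section{Degeneration to a union of toric varieties}

We degenerate $\Spec R$ along more and more poles. Each step enlarges the torus acting on the limit. The point is that finitely many steps produce dense orbits.

\subsection{Rees algebras}

Call a filtration $g=\min(v_1,\dots,v_p)$ of $R$ {\bf admissible} if the $v_a$ are integer valued poles of $\Theta$ which take the same positive value on $t$. For a finite set $S=\{g_1,\dots,g_N\}$ of admissible filtrations, let $A_S\subset R[s_1^{\pm1},\dots,s_N^{\pm1}]$ be spanned by the elements
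\[
fs^{-j},\qquad f\in R_k,\quad j\in\Z^N,\quad g_i(f)\geq j_i\ \text{ for all }i.
\]
Such an element has {\bf degree} $k$ and {\bf weight} $(k,j)$. The weights define an action of a torus $T_S$ on $U_S=\Spec A_S$. Put $b_i=g_i(t)$ and $s_0=t\prod s_i^{-b_i}$.

\begin{lm}
$A_S$ is finitely generated and normal. The invariant form $\Theta_S=\Theta\wedge\dlog s_1\wedge\dots\wedge\dlog s_N$ is crepant on $U_S$, with divisor $-\sum_{i=0}^N\dv s_i$.
\end{lm}
\begin{pf}
Extend each valuation occurring in $g_i$ as in (F5), with value 1 on $s_i$ and 0 on the other variables. The extensions are poles and have value 0 on $s_0$. The ring $A_S$ is the intersection of $R[s^{\pm1}]$ with their valuation rings. This gives normality and the divisor of $\Theta_S$, and (F5) gives crepancy.

For finite generation we use induction on $N$. Extend a further admissible $g$ to $A_S$, with value 0 on $s_1,\dots,s_N$. It is then a minimum of poles of $\Theta_S$, and $A_{S\cup\{g\}}$ is its extended Rees algebra. Apply (F1).
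\end{pf}

Let $Y_S=\{s_0=\dots=s_N=0\}$, with the reduced structure. The degree zero part of $A_S$ is generated by $\cO(C)$ and $s_0,\dots,s_N$. So $Y_S$ is a cone, and by (F3) it has pure dimension $n+1$.

\begin{thm}\label{toric}
For a maximal degeneration there is an $S$ such that every component of $Y_S$ contains a dense $T_S$-orbit.
\end{thm}

Let $Z$ be a component of $Y_S$ and $Q_Z$ the cone spanned by the weights of $\cO(Z)$. All cones below are rational polyhedral, and all weights are rational. For a face $F$ of $Q_Z$, the elements with weights in $F$ span a subring $\cO(Z)_F$. It is also a quotient ring, and so defines a subvariety $Z_F\subset Z$. Let $K_F$ be the field of invariant rational functions on $Z_F$.

For $q\neq0$ in the relative interior of $F$, put
\[
d(Z,q)={\rm tr.deg}\,K_F=\dim\Proj\textstyle\bigoplus_l\cO(Z)_{lq}.
\]
For a nonzero cone $P\subset Q_Z$, let $d(Z,P)$ be the maximum of $d(Z,q)$ on $P$. It is attained throughout the relative interior of $P$. The subring with weights in $P$ has dimension $\dim P+d(Z,P)$. Theorem \ref{toric} says that all these numbers $d$ can be made zero.

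Let $S\subset S'$. The open set of $U_{S'}$ where the new variables are nonzero is $U_S\times(\C^*)^{S'\setminus S}$. A {\bf descendant} of $Z$ is a component of $Y_{S'}$ lying in the closure of $Z\times(\C^*)^{S'\setminus S}$. By (F3), each component of $Y_{S'}$ descends from exactly one component of $Y_S$, and this relation is transitive. Write $\pi$ for the projection of weight spaces.

If $S'=S\cup\{g\}$, the closure above has coordinate ring
\begin{equation}\label{rees}
\textstyle\bigoplus_j\{f\in\cO(Z):\bar g(f)\geq j\}\,s^{-j},
\end{equation}
where $\bar g$ is the quotient filtration induced by $g$. The ring of a descendant $Z'$ is a quotient of the associated graded ring of $\bar g$. By induction, for any $S'$ we obtain
\[
\textstyle\sum_{\pi(q')=q}\dim\cO(Z')_{q'}\leq\dim\cO(Z)_q.
\]
Let $P\subset Q_Z$ and suppose $P'=Q_{Z'}\cap\pi^{-1}P$ is nonzero. Comparing growth rates over a ray in the relative interior of $\pi(P')$ gives
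\begin{equation}\label{mono}
\dim P'-\dim\pi(P')+d(Z',P')\leq d(Z,P).
\end{equation}

\subsection{Lowering the complexity}

\begin{prop}\label{lower}
Let $F$ be a face of $Q_Z$ with $d=d(Z,F)\geq1$. Let $P\subset F$ be a cone such that $d(Z,q)=0$ for all nonzero $q\in P\cap\partial F$. Then there is an admissible $g$ such that $d(Z',q')<d$ for every descendant $Z'\subset Y_{S\cup\{g\}}$ and every nonzero $q'\in Q_{Z'}\cap\pi^{-1}P$.
\end{prop}
\begin{pf}
First note that $Z_F$ is an lc centre of $U_S$. This is clear if $F=Q_Z$. Otherwise, a linear function on weights supporting $Q_Z$ along $F$ defines a pole of $\Theta_Z$ by (F5), and Lemma \ref{lift} applies. Let $V$ be the union of the lc centres of $U_S$ that do not contain $Z_F$. By (F2), $Z_F$ is normal outside $V$.

\step{Step 1. Some function with weight in the relative interior of $F$ is nonzero at a point of $V\cap Z_F$.}

Fix $q$ in the relative interior of $F$. The quotient $\cX_q=\Proj\bigoplus_l(A_S)_{lq}$ is a projective model of $\cX^*$, because all $b_i$ are positive. The semistable part of $Z_F$ maps onto a $d$-dimensional subvariety $W\subset\cX_q$. By (F5), $W$ is the centre of a pole of $\Theta_\cX$. Realize this pole on a simple normal crossing model dominating $\cX_q$, and blow up the point given by (F6). We get a pole $x'$ centred at a closed point $p\in W$.

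Let $v^0$ be an invariant extension of $x'$ to the function field of $U_S$. Let $f_\alpha$ be homogeneous generators of $A_S$, with weights $q_\alpha$. Minimize $\sum c_\alpha v^0(f_\alpha)$ over all $c_\alpha\geq0$ with $\sum c_\alpha q_\alpha=q$. The minimum is finite, since monomials of weight zero lie in $\cO(C)$. Linear programming duality gives a rational linear function $\xi$ of the weight with the following property: the valuation $v^0-\xi$ is nonnegative on all $f_\alpha$, and vanishes on a monomial whose weight is a positive multiple of $q$.

So $v^0-\xi$ is a pole on $U_S$. Its centre $V'$ has nonempty semistable part, which maps to $p$. Since $d\geq1$, $V'$ does not contain $Z_F$, and so $V'\subset V$. A good quotient separates disjoint closed invariant sets. Hence $V'$ and $Z_F$ share a semistable point.

\step{Step 2. A filtration on $Z^\nu$.}

Choose poles centred on the components of $V$. By (F1), a sufficiently divisible step of their minimum is an invariant ideal $\fa$ with zero set $V$, whose Rees valuations are among the chosen poles. So $\Theta_S$ is crepant on the normalized blow-up of $\fa$. Applying (F4) to the strict transform of $Z$, we see that all Rees valuations of $\fa\cO(Z^\nu)$ are poles of $\Theta_Z$.

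We normalize the Rees valuations of an ideal to have value 1 on it. They form the unique minimal set of valuations whose minimum is the asymptotic order along the ideal \cite[Chapter 10]{HS}.

Let $\fa_F$ be the image of $\fa$ in $\cO(Z)_F$, and consider the finite extension $\cO(Z)_F\subset\cO(Z^\nu)_F$. Since $F$ is a face, the asymptotic order along $\fa\cO(Z^\nu)$ restricts on $\cO(Z^\nu)_F$ to the asymptotic order along $\fa_F\cO(Z^\nu)_F$. The Rees valuations of the latter ideal are all the extensions of those of $\fa_F$. Therefore:
\begin{itemize}
\item[($*$)] Every extension to $\cO(Z^\nu)_F$ of a Rees valuation of $\fa_F$ is the restriction of a Rees valuation of $\fa\cO(Z^\nu)$.
\end{itemize}

Call a Rees valuation of $\fa_F$ {\it vertical} if it is nontrivial on $K_F$. A non-vertical one is given on homogeneous elements by a linear function of the weight, which is positive on the relative interior of $F$. Each component of the zero set of $\fa_F$ is the centre of a Rees valuation. So by Step 1 a vertical one exists.

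Let $u_1,\dots,u_p$ be the Rees valuations of $\fa\cO(Z^\nu)$ that restrict to vertical Rees valuations of $\fa_F$. Multiply them by a common integer to make them integer valued, and put $g_Z=\min u_a$.

Consider the pairs $(q,m)$ with $m\geq0$ that are {\it realized} by a nonzero $f\in\cO(Z^\nu)_q$ with $g_Z(f)\geq m$. By (F1) on $Z^\nu$, they span a rational polyhedral cone, every rational point of which has a realized multiple. Write the part of this cone over $P$ as $\{0\leq m\leq m(q)\}$, and choose generators $(q_\beta,m_\beta)$ for it.

\step{Step 3. After scaling, each generator is realized by some $f_\beta\in\cO(Z)$.}

Let $f\in\cO(Z^\nu)$ realize $(q_\beta,m_\beta)$. If $q_\beta\in\partial F$, then $d(Z,q_\beta)=0$. The spaces $\cO(Z^\nu)_{lq_\beta}$ then have dimension at most one, so a power of $f$ lies in $\cO(Z)$. If $m_\beta=0$, any nonzero element of $\cO(Z)_{lq_\beta}$ will do.

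In the remaining case, let $f'$ be the norm of $f$ in the normalization of $\cO(Z)_F$, and let $l$ be the degree of the field extension. Then $f'$ has weight $lq_\beta$. By ($*$), $g_Z(f')\geq lm_\beta>0$. Every Rees valuation of $\fa_F$, vertical or not, is therefore positive on $f'$. So $f'$ vanishes on the preimage of $V\cap Z_F$, which contains the preimage of the non-normal locus. A power of $f'$ lies in the conductor, hence in $\cO(Z)_F$.

\step{Step 4. The filtration $g$.}

Lift each $f_\beta$ to a homogeneous element of $A_S$. Apply Lemma \ref{lift} to all the $u_a$, with one $M$ so large that equality holds on these lifts. The resulting poles $v_a$ have the same value $M(1+\sum b_i)$ on $t$. So $g=\min v_a|_R$ is admissible, and for large $M$ it is not in $S$.

On homogeneous elements of $A_S$, the extension of $g$ differs from $\min v_a$ by a linear function of the weight. After a linear change of the index $j$, we may therefore use $\min v_a$ to define $\bar g$ in (\ref{rees}). Then $\bar g\leq g_Z$. Taking monomials in the $f_\beta$, we find for each $q\in P$ an $l>0$ and a nonzero $f\in\cO(Z)_{lq}$ with
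\begin{equation}\label{attain}
\bar g(f)\geq l\,m(q).
\end{equation}

Suppose that $d(Z',q')\geq d$, where $q'=(q,j)$ and $q\in P$. By (\ref{mono}), $q$ is in the relative interior of $F$. The domain
\[
E=\textstyle\bigoplus_l\{f\in\cO(Z)_{lq}:\bar g(f)\geq lj\}
\]
has dimension at most $d+1$. It surjects onto $\bigoplus_l\cO(Z')_{lq'}$, which has dimension at least $d+1$. So the surjection is an isomorphism and $\dim E=d+1$. Elements with $\bar g(f)>lj$ lie in its kernel, so they are zero. By (\ref{attain}), $j\geq m(q)$. Hence $u_a\geq l\,m(q)$ on $E_l$ for every $a$.

Suppose that for some $a$ equality held on all nonzero homogeneous elements of $E$. Then $u_a$ would be trivial on the degree zero fraction field of $E$. The field $K_F$ is algebraic over this field, so $u_a$ would not be vertical. Thus for each $a$ some homogeneous element of $E$ gives strict inequality. Their product $f\in E_l$ has $g_Z(f)>l\,m(q)$. This contradicts the definition of $m(q)$.
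\end{pf}

\subsection{Termination}

\begin{pf}[Proof of Theorem \ref{toric}]
Consider triples $(S,Z,P)$ with $P\subset Q_Z$ a cone. For $S'\supset S$, the {\it descendant triples} are the $(S',Z',Q_{Z'}\cap\pi^{-1}P)$ with $Z'$ a descendant of $Z$. Say that $S'$ {\it resolves} the triple if $d=0$ for all of these whose cone is nonzero. By (\ref{mono}), any larger set then resolves it too.

Call a triple {\it persistent} if no $S'$ resolves it. Since we may take unions of resolving sets, a persistent triple has a persistent descendant triple for every $S'$. Likewise, if its cone is cut into finitely many pieces, one piece is persistent. It suffices to show that no triple is persistent.

Suppose otherwise, and choose a persistent $(S,Z,P)$ for which the pair $(\dim P+d(Z,P),\,d(Z,P))$ is lexicographically least. Put $e=\dim P$ and $d=d(Z,P)\geq1$. By minimality, every persistent subcone of $P$ has dimension $e$. By minimality and (\ref{mono}), every persistent descendant triple has the same $e$ and $d$, and $\pi$ is injective on its cone.

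Enumerate the nonzero rational linear functions on the span of $P$. Cutting successively by their zero sets, we find persistent cones $P\supset P_1\supset P_2\supset\cdots$ such that each function has constant sign on some $P_i$. These signs define a total order $\succ$ on the space of rational linear functions. An ordered ${\bf Q}$-vector space of finite dimension has finitely many archimedean classes. So there is $h\succ0$ such that every $\ell\succ0$ has a multiple $N\ell\succ h$.

The cone $P\cap\{h=0\}$ has dimension less than $e$, so it is resolved by some $S'$. Among the finitely many descendants of $Z$ in $Y_{S'}$, choose $Z'$ such that $Q_{Z'}\cap\pi^{-1}P_i$ is persistent for all $i$. Identify $P'=Q_{Z'}\cap\pi^{-1}P$ with its image under $\pi$, and write it as $\{\ell_1,\dots,\ell_r\geq0\}$ with $\ell_a\neq0$. It meets each $P_i$ in dimension $e$, so all $\ell_a\succ0$. Choose $N$ with $N\ell_a\succ h$ for all $a$, and put
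\[
P''=\{h\geq0,\ N\ell_a\geq h\ \text{ for all }a\}\subset P'.
\]
This cone contains $P_i$ for large $i$, so $(S',Z',P'')$ is persistent.

Let $F$ be the smallest face of $Q_{Z'}$ containing $P'$. Points of $P''$ with $h>0$ lie in the relative interior of $P'$, hence in that of $F$. At nonzero points of $P''$ with $h=0$ we have $d(Z',\cdot)=0$, by the choice of $S'$. So Proposition \ref{lower} applies to $P''$. It gives a set $S'\cup\{g\}$ for which all descendant triples have smaller $d$. None of them can be persistent, a contradiction.
\end{pf}

\section{Adapted sections and the base of the fibration}

In this section Theorem \ref{toric} is turned into a statement about a single smooth fibre. That statement is all that section 5 will use.

\subsection{Adapted sections}

Let $X$ be a projective $n$-fold with a nowhere vanishing holomorphic $n$-form $\Omega$. Let $(\theta_v)$ be finitely many sections of an ample bundle $L$, without common zeros. In a local trivialization put $y_v=\log|\theta_v|^2$ and $\vartheta_v=\arg\theta_v$, and let
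\[
I(x)=\{v:y_v(x)\geq\max y(x)-10\}.
\]
For a set $K$ of indices, $z_K=[\theta_v]_{v\in K}$ maps the open set where these sections are nonzero to the torus $(\C^*)^K/\C^*$. We write $\dlog z_K$ for the pullback of an invariant volume form, and $y_K\in\R^K/\R$ for the class of $(y_v)_{v\in K}$.

\begin{de}
The sections are {\bf adapted} if:

(A1) For every $x$, the map $z_{I(x)}$ is a submersion at $x$. In particular $|I(x)|\leq n+1$.

(A2) If $|I|=n+1$, then on each component of $X[I]=\{x:I(x)=I\}$ the function $\Omega/\dlog z_I$ takes values in an open half-plane bounded by a line through $0$.
\end{de}

\begin{lm}\label{generic}
Let $(\theta_v)_{v\in I}$ be sections of $L$ on $\cX^*$, and let $a_v>0$. Suppose $c\in\R^I$ avoids a certain finite set of hyperplanes $\langle b,c\rangle={\rm const}$, where $b\in\Z^I\setminus0$ and $\sum b_v=0$. Then for small $t>0$, the map $z_I$ is a submersion at all points of $X_t$ where the numbers $|a_vt^{c_v}\theta_v|^2$ are nonzero and have ratios at most $e^{10}$.
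\end{lm}
\begin{pf}
By generic smoothness, the critical values lie in the zero set of a nonzero Laurent polynomial $\sum h_b(t)z^b$. Require the numbers $\ord_0h_b-\langle b,c\rangle$ to be distinct. At the points in question, one term then dominates the others as $t\to0$.
\end{pf}

\begin{prop}\label{exist}
In a maximal degeneration, $X_t$ has adapted sections of a power of $L$ for small $t>0$.
\end{prop}
\begin{pf}
Take $S$ as in Theorem \ref{toric}, and form $\Proj A_S$ with respect to the degree. Choose elements $f_v=\theta_vs^{-j_v}$ of the same degree $k>0$ without common zeros on it. Let $q_v=(k,j_v)$ be their weights.

The variety $Y_S$ has finitely many orbits. On each of them, an integer relation $\sum b_vq_v=0$ among the weights of nonvanishing $f_v$ makes $\sum b_v\log|f_v|$ constant. So we can choose constants $a_v>0$ with the following property: at every point of $\Proj\cO(Y_S)$, the $v$ for which $\log|a_vf_v|^2$ is within 11 of the maximum have linearly independent weights. It suffices to make $|\sum b_v\log a_v|$ large for each of the finitely many minimal relations.

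Choose $w_1,\dots,w_N>0$ with $\sum b_iw_i<1$, where again $b_i=g_i(t)$. The fibre of $\Proj A_S$ over the point $(t,\ s_i=t^{w_i})$ is $X_t$. On it $a_vf_v$ becomes $a_vt^{-\langle w,j_v\rangle}\theta_v$, and these are our sections.

As $t\to0$, all of $s_0,\dots,s_N$ tend to zero, so these fibres accumulate only on $\Proj\cO(Y_S)$. Hence for small $t$ each $I(x)$ has independent weights. For such a set $I$ and $b$ as in Lemma \ref{generic}, we have $\sum b_vj_v\neq0$. So for generic $w$ that lemma gives (A1).

Let $|I|=n+1$. As $t\to0$, the set $X_t[I]$ accumulates on disjoint compact subsets of the open orbits of some components of $Y_S$. Along such an orbit, $(s_0,\dots,s_N,(f_v)_{v\in I})$ is \'etale, by (F3) and the independence of the weights. Therefore the invariant function
\[
\Theta_S\Big/\Big(\bigwedge_{i=0}^N\dlog s_i\wedge\bigwedge_{v\in I}\dlog f_v\Big)
\]
is regular along the orbit, and is a nonzero constant on it. On $X_t$ this function is $\pm\Omega/\dlog z_I$. This proves (A2).
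\end{pf}

\subsection{The base}

Fix adapted sections. Let $\max_\eta(y)$ be the expectation of $\max_v(y_v+h_v)$, where the $h_v$ are independent, with a smooth density that is positive exactly on $(-\eta/2,\eta/2)$. This is a smooth convex function. Its gradient is a probability vector, with support
\[
K=\{v:y_v>\max y-\eta\}.
\]
Its Hessian is the Laplacian of the complete graph on $K$, with positive weights. Where the support is $K$, the gradient depends only on $y_K$. It maps the convex set $D_K^\eta=\{y_K:\max y_K-\min y_K<\eta\}$ diffeomorphically onto the open simplex on $K$.

Put $\varphi_0=\max_1(y)$ and $\varphi_1=\max_2(y)$. These are potentials of smooth metrics on $L$. Their gradients $\mu$ and $\nu$ are smooth maps from $X$ to the standard simplex. Let $J$ be the complex structure and $d^cu=-\frac12du\circ J$. The forms
\[
\omega_0=dd^c\varphi_0=\sum d\mu_v\wedge d\vartheta_v,\qquad\omega_1=dd^c\varphi_1=\sum d\nu_v\wedge d\vartheta_v
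\]
are semipositive, and $\ker\omega_1=\ker dz_{\supp\nu}$.

By (A1) and a partition of unity, there are smooth vector fields $R_v$ on $X$ such that, at each $x$ and for all $v',v''\in I(x)$,
\begin{equation}\label{radial}
R_v(y_{v'}-y_{v''})=\delta_{vv'}-\delta_{vv''},\qquad R_v(\vartheta_{v'}-\vartheta_{v''})=0.
\end{equation}

Define a $\Delta$-complex $B$ as follows. Its simplices $\rho$ with vertex set $K$ correspond to the components $X_\rho$ of $\{\supp\nu\supset K\}$. The simplex $\rho$ is a face of $\rho'$ when its vertex set is contained in that of $\rho'$ and $X_{\rho'}\subset X_\rho$. By (A1), $\dim B\leq n$. The map $\mu$ lifts to a continuous map $\tilde\mu:X\to B$.

\begin{lm}\label{monotone}
The map $\tilde\mu$ is surjective with connected fibres.
\end{lm}
\begin{pf}
Fix $K$ and $\eta\in\{1,2\}$. The flow of $-\sum_{v\notin K}R_v$ preserves $y_K$ and the set where the support contains $K$. In time 4 it carries this set into the subset
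\[
\{y_K\in D^\eta_K,\quad y_v\leq\max y_K-\eta\ \text{ for }v\notin K\}
\]
where the support equals $K$, and it preserves this subset. The subset is a trivial bundle over $D_K^\eta$. Indeed, a segment in $D_K^\eta$ is lifted by the flow of $\sum_{v\in K}\dot y_vR_v+(\max y_K)^{\textstyle\cdot}\sum_{v\notin K}R_v$.

So the components of the set where the support contains $K$ correspond bijectively to the components of any one fibre. Finally, the first flow carries the fibre over $y_K=0$ for $\eta=1$ into the one for $\eta=2$, and preserves both. So the components for $\eta=1$ and $\eta=2$ correspond under inclusion.
\end{pf}

\subsection{Torus actions}

Let $\Gamma$ be a subcomplex of the $(n-2)$-skeleton of $B$. A {\bf torus structure off $\Gamma$} is a free action of a compact $n$-torus $T_\rho$ on $X_\rho$, for each simplex $\rho\not\subset\Gamma$, satisfying three conditions. Here $K$ is the vertex set of $\rho$ and $v_0\in K$.

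\begin{itemize}
\item[(T1)] The map $z_K$ is equivariant for a homomorphism $T_\rho\to(S^1)^K/S^1$. If $\rho\subset\rho'$, then $X_{\rho'}$ is $T_\rho$-invariant, and the two actions on it agree up to an isomorphism of tori.
\end{itemize}
It follows that $\mu$, $\nu$ and the forms $d^c(\varphi_i-y_{v_0})$ are invariant, and that averaging is well defined on $\bigcup_{\rho\not\subset\Gamma}X_\rho$. Evaluating $d^c(\varphi_0-y_{v_0})=\sum\mu_v\,d(\vartheta_v-\vartheta_{v_0})$ on the generators of the action gives a map $a_\rho\circ\tilde\mu$. Here $a_\rho$ is a piecewise affine map from the open star of $\rho$ to ${\rm Lie}(T_\rho)^*$.
\begin{itemize}
\item[(T2)] The map $a_\rho$ is injective.
\item[(T3)] There is a K\"ahler form $dd^c\psi$, with $\psi$ a potential on $L$, whose average is positive on the complex lines in $\ker\omega_1$.
\end{itemize}

\begin{prop}\label{torus}
There is a torus structure off the $(n-2)$-skeleton. Every $(n-1)$-simplex of $B$ lies in exactly two $n$-simplices.
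\end{prop}
\begin{pf}
Let $|I|=n+1$. By (A1), $z_I$ makes $X[I]$ a finite covering of the product of a convex set with $(S^1)^n$. So each component carries a free action of a covering torus. The components correspond to the $n$-simplices $\sigma$ with vertex set $I$, and they contain the sets $X_\sigma$. This defines $T_\sigma$.

Let $\rho$ have vertex set $K$ with $|K|=n$. The fibres of $z_K$ on $X_\rho$ are smooth curves. They have no compact components, since $\{\theta_{v_0}\neq0\}$ is affine. Each consists of a compact part, where $y_v\leq y_{v_0}-6$ for all $v\notin K$, together with ends, where $y_v>y_{v_0}-7$ for one $v\notin K$. Each end lies in a component of $X[K\cup\{v\}]$, and $\theta_v/\theta_{v_0}$ makes it a finite covering of an annulus. By Ehresmann's theorem these curves form a bundle.

The form $\Omega/\dlog z_K$ restricts to a holomorphic 1-form without zeros on each curve. On an end it equals $G\dlog(\theta_v/\theta_{v_0})$, where $G$ takes values in a half-plane by (A2). By the Poincar\'e-Hopf theorem, every component of the curve has Euler characteristic zero, so it is an annulus.

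The periods of this 1-form over the two ends add up to zero. By (A2) again, the two ends belong to different $n$-simplices $\sigma_\pm$. Since $X_\rho$ is connected, this pair is the same for all the annuli. So $\sigma_\pm$ are the only $n$-simplices containing $\rho$.

The space of annuli is $D_K^2\times T'$, where $T'$ is a finite covering torus of $(S^1)^{n-1}$. The homomorphisms $T_{\sigma_\pm}\to T'$ have circles as kernels. Splittings $T_{\sigma_\pm}\cong T'\times S^1$ trivialize the two ends of the annulus bundle.

The group of diffeomorphisms of an annulus fixing the ends has contractible components, indexed by the Dehn twists \cite{ES}. So the only obstruction to extending the trivializations lies in $H^1(T',\Z)={\rm Hom}(T',S^1)$. Changing one splitting by a character changes the obstruction by that character, so we can make it vanish. The product action of $T'\times S^1$ on $X_\rho$ then satisfies (T1).

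The map $a_\rho$ is affine and injective on each of $\sigma_\pm$. Its component along $S^1$ vanishes on $\rho$. It has opposite signs on $\sigma_+$ and $\sigma_-$, because the two ends induce opposite orientations on the circle. This gives (T2).

Finally, $\ker\omega_1$ is either zero or the tangent line of an annulus. The action permutes the annuli and preserves their orientations. So (T3) holds for every K\"ahler form.
\end{pf}

\section{Lagrangian torus fibration}

We now construct the fibration, examine its smooth and singular fibres, and complete the proof of Theorem \ref{main}.

\begin{thm}\label{fib}
Suppose $X$ has adapted sections of $L$ and a torus structure off $\Gamma$. For any K\"ahler form in $c_1(L)$ there is a continuous surjection $f:X\to B$ with connected isotropic fibres, which is a smooth Lagrangian torus bundle over $B\setminus\Gamma$. The local system $H_1(f^{-1}(b),\Z)$ on $B\setminus\Gamma$ is given by the lattices of the tori $T_\rho$.
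\end{thm}

By Moser's theorem it is enough to prove this for one symplectic form that tames $J$ and is cohomologous to $\omega_0$.

\subsection{The flow}

Choose $a>0$ such that $\nu_v>a$ wherever $y_v\geq\max y-1$. Let $h$ be a smooth function with values in $[0,1]$, equal to 0 on $[0,a/2]$ and to 1 on $[a,1]$. For $\rho\not\subset\Gamma$, let $\chi_\rho$ be $\prod_{v\in\rho}h(\nu_v)$ on $X_\rho$ and zero elsewhere. Put $\chi=1-\prod_\rho(1-\chi_\rho)$. This function is smooth and invariant, and $d\chi$ vanishes on $\ker\omega_1$.

Take $\psi$ as in (T3). Let $\epsilon$ run through the numbers $1/l$, and put
\[
u=\varphi_1-\varphi_0+\epsilon(\psi-\varphi_1).
\]
After a small perturbation of $\psi$, which preserves (T3) on the support of $\chi$, we may assume the following for all $\epsilon$ and $K$.
\begin{itemize}
\item[(G)] Where $z_K$ is a submersion, the restriction of $u$ to a fibre of $z_K$ has finitely many critical points on each level.
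\end{itemize}
Indeed, let $p$ be the real dimension of the target of $z_K$. For $p+2$ distinct points to lie in one fibre, be critical on it, and have the same value is a condition of codimension $2n(p+2)+1$. So (G) follows from multijet transversality \cite[II.4]{GG}.

Let $\beta_0=d^c(\psi-\varphi_1)$, let $\bar\beta_0$ be its average, and put
\[
\beta=\beta_0+\chi(\bar\beta_0-\beta_0),\qquad\omega=\omega_1+\epsilon\,d\beta.
\]
By (T3), $d\beta$ is positive on the complex lines in $\ker\omega_1$. Fix a Riemannian metric. By compactness there is $c>0$ such that, for small $\epsilon$ and all tangent vectors $e$,
\begin{equation}\label{tame}
\omega(e,Je)\geq\tfrac12\omega_1(e,Je)+c\epsilon|e|^2.
\end{equation}

For $0<\delta\leq1$ consider the symplectic forms
\[
\omega^\delta=(1-\delta)\omega_0+\delta\omega=\omega_0+\delta\,d\alpha,\qquad\alpha=d^c(\varphi_1-\varphi_0)+\epsilon\beta.
\]
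Define $W_\delta$ by $\iota_{W_\delta}\omega^\delta=-\alpha$. Let $\Psi_\delta$ be its flow, with $\Psi_1={\rm id}$. Then $\Psi_\delta^*\omega^\delta=\omega$. We shall let $\delta$ tend to zero.

\begin{lm}\label{trap}
If $\epsilon$ is small, there is $\kappa<a/2$ with the following property. Along every trajectory, each $\mu_v$ has a limit $b_v$ as $\delta\to0$, and
\begin{equation}\label{cons}
|(1-\delta)\mu_v+\delta\nu_v-b_v|\leq\kappa\delta\qquad(0<\delta\leq1).
\end{equation}
\end{lm}
\begin{pf}
We first show that $\sup_{x,\delta}\epsilon\delta|W_\delta|\to0$ as $\epsilon\to0$. Put $e=W_\delta/|W_\delta|$. By (\ref{tame}),
\[
\delta|W_\delta|\left(\tfrac12\omega_1(e,Je)+c\epsilon\right)\leq|\alpha(Je)|.
\]
Suppose $\epsilon\delta|W_\delta|\geq\gamma>0$ along a sequence with $\epsilon\to0$. Then $\omega_1(e,Je)\to0$, so a subsequence of the vectors $e$ converges to a vector in $\ker\omega_1$. The form $d^c(\varphi_1-\varphi_0)$ vanishes on this complex subspace. So $\alpha(Je)\to0$, which contradicts $|\alpha(Je)|\geq c\gamma$.

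Put $\xi=2JR_v$, which is independent of $\epsilon$. By (\ref{radial}),
\[
\iota_\xi\omega_0=-d\mu_v,\qquad\iota_\xi\omega_1=-d\nu_v,\qquad d^c(\varphi_1-\varphi_0)(\xi)=\nu_v-\mu_v.
\]
For $H=(1-\delta)\mu_v+\delta\nu_v$ we get $dH=-\iota_\xi\omega^\delta+\delta\epsilon\,\iota_\xi d\beta$. Along a trajectory, therefore,
\[
\frac{dH}{d\delta}=\nu_v-\mu_v-\alpha(\xi)+\delta\epsilon\,d\beta(\xi,W_\delta)=-\epsilon\beta(\xi)+\delta\epsilon\,d\beta(\xi,W_\delta).
\]
The right side tends to zero uniformly with $\epsilon$. Integrating from $0$ to $\delta$ gives (\ref{cons}).
\end{pf}

Fix such an $\epsilon$. By (\ref{cons}), $\mu\circ\Psi_\delta$ converges uniformly. The map from $B$ to the standard simplex is simplicial and finite-to-one, so the continuous family of lifts also converges uniformly. We define
\[
f=\lim_{\delta\to0}\tilde\mu\circ\Psi_\delta:X\to B.
\]
This map is continuous and surjective.

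Its fibres are connected. Indeed, let $O$ be a connected open neighbourhood of $b$, with closure in an open set $O'$. By Lemma \ref{monotone}, $(\tilde\mu\circ\Psi_\delta)^{-1}(O)$ is connected. For small $\delta$ it lies between $f^{-1}(b)$ and $f^{-1}(O')$. So $f^{-1}(b)$ has arbitrarily small connected neighbourhoods.

\subsection{Smooth fibres}

Let $b$ be interior to a simplex $\rho\not\subset\Gamma$, and let $O$ be a small neighbourhood of $b$. For all $\delta$ below some $\delta_0$, the set $\Psi_\delta(f^{-1}O)$ lies in the invariant open subset of $X_\rho$ where $\mu_v>0$ for all $v\in\rho$. There $\chi=1$. So $\alpha$, $\omega^\delta$ and $W_\delta$ are $T_\rho$-invariant, and so is the set $\Psi_\delta(f^{-1}O)$.

The form $\lambda_\delta=d^c(\varphi_0-y_{v_0})+\delta\alpha$ is an invariant primitive of $\omega^\delta$. Its values on the generators $\xi$ of $T_\rho$ form a moment map $m_\delta$. Along trajectories,
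\[
\tfrac d{d\delta}\lambda_\delta(\xi)=\alpha(\xi)-\omega^\delta(\xi,W_\delta)=0.
\]
Letting $\delta\to0$ gives $a_\rho\circ f=m_{\delta_0}\circ\Psi_{\delta_0}$ on $f^{-1}O$.

The action is free, so the right side is a submersion. By (T2), $a_\rho$ is a chart on $O$. In this chart $f$ is a proper submersion. Its fibres are connected, $n$-dimensional and invariant. So each is carried by $\Psi_{\delta_0}$ to a single orbit, which is a Lagrangian torus. The charts $a_\rho$ differ by affine maps, by (T1). This proves the assertions of Theorem \ref{fib} over $B\setminus\Gamma$.

\subsection{Singular fibres}

Let $b$ be interior to a simplex $\rho\subset\Gamma$ with vertex set $K$. Consider a trajectory starting in $f^{-1}(b)$. For $v\notin K$ we have $b_v=0$, so (\ref{cons}) gives $\nu_v\leq\kappa<a/2$ at all times. For small $\delta$ the trajectory therefore stays in a compact subset of the open set
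\[
O_\rho=\{x\in X_\rho:\ \mu_v>0\ (v\in K),\quad\nu_v<a/2\ (v\notin K)\}.
\]
On $O_\rho$ we have $\chi=0$, since all faces of $\rho$ lie in $\Gamma$. Hence $\alpha=d^cu$ and $\omega$ is K\"ahler there. Moreover $z_K$ is a submersion on $O_\rho$, and $\omega_0$ is the pullback by $z_K$ of a K\"ahler form.

Use the time $s=-\log\delta$. The equation of motion becomes
\[
\dot x=V(x,\delta)=\tfrac12\delta\,\nabla^\delta u,
\]
where $\nabla^\delta$ is the gradient for the metric of $\omega^\delta$. Split $TX$ into $\ker dz_K$ and its $\omega$-orthogonal complement. The splitting is orthogonal for every $\omega^\delta$. On the first summand $\omega^\delta=\delta\omega$. On the second, $\omega^\delta$ remains nondegenerate at $\delta=0$. Therefore
\begin{equation}\label{slow}
V(x,\delta)=\tfrac12\nabla^{\rm fib}u+\delta\,V_1(x,\delta),
\end{equation}
where $\nabla^{\rm fib}$ is the gradient along the fibres of $z_K$, and $V_1$ is smooth up to $\delta=0$.

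\step{Trajectories converge.}
By (\ref{slow}), $z_K$ converges along the trajectory, and $\dot u=\frac12|\nabla^{\rm fib}u|^2+O(e^{-s})$. So $u$ converges and $|\nabla^{\rm fib}u|^2$ is integrable. Being uniformly continuous in $s$, it tends to zero. The limit set of the trajectory is thus a connected set of fibrewise critical points, in one fibre and on one level. By (G) it is a single point $x_\infty$.

\step{Trapped trajectories separate slowly.}
Let $\Lambda=D_xV(x_\infty,0)$ in local coordinates. Choose $\gamma\in(0,1/4)$ which is not the real part of an eigenvalue of $\Lambda$. We claim that there is a closed ball $N$ around $x_\infty$ such that, for all large $s_1$, any two trajectories that stay in $N$ for $s\geq s_1$ satisfy
\begin{equation}\label{sep}
|x(s)-x'(s)|\leq Ce^{s/4}|x(0)-x'(0)|\qquad(s\geq s_1),
\end{equation}
with $C$ depending only on $N$ and $s_1$.

The difference $w=x-x'$ solves $\dot w=(\Lambda+E(s))w$, where $E$ is as small as we like. Split $w=w_++w_-$ according to the real parts of eigenvalues above and below $\gamma$, and use adapted norms. The cone $|w_+|>|w_-|$ is forward invariant, and in it $|w_+|$ grows at least like $e^{\gamma s}$. Since $w$ is bounded, it never enters this cone. Then $|w_-|$ grows at most like $e^{\gamma s}$, and (\ref{sep}) follows.

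\step{The fibre is isotropic.}
The interiors of countably many balls $N$ cover all the limit points. So $f^{-1}(b)$ is a countable union of compact sets
\[
A=\{x\in f^{-1}(b):x(s)\in N\text{ for all }s\geq s_1\}.
\]
For all trajectories from $A$, the limit of $y_K$ is the same, because it is determined by $b$. By (\ref{slow}), $\dot y_K$ is $e^{-s}$ times a smooth function of $(x,\delta)$. Integrating from $s$ to $\infty$ and using (\ref{sep}), we get
\[
|y_K(x(s))-y_K(x'(s))|\leq C'e^{-3s/4}|x(0)-x'(0)|.
\]

Let $e,e'$ lie in the tangent cone of $A$ at some point, and let $e(s),e'(s)$ be their images under the flow. Passing to difference quotients in the last two estimates gives
\[
|e(s)|=O(e^{s/4}),\qquad|dy_K(e(s))|=O(e^{-3s/4}),
\]
and the same for $e'$. On $O_\rho$, every term of $\omega_0=\sum d\mu_v\wedge d\vartheta_v$ contains a factor $dy_K$. Hence
\[
\omega(e,e')=(1-\delta)\,\omega_0(e(s),e'(s))+\delta\,\omega(e(s),e'(s))=O(e^{-s/2}).
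\]
The left side does not depend on $s$, so it is zero. This completes the proof of Theorem \ref{fib}.\hfill$\Box$

\subsection{Topology of the base}

\begin{pf}[Proof of Theorem \ref{main}]
Apply Propositions \ref{exist} and \ref{torus} and Theorem \ref{fib} to $X=X_t$, with $\Gamma$ the $(n-2)$-skeleton.

All fibres have dimension at most $n$, so $\dim f^{-1}(\Gamma)\leq2n-2$. A closed set of this dimension is nowhere dense and separates no connected open subset of $X$ (for both statements see \cite{HW}). So $O\setminus\Gamma$ is nonempty and connected for every nonempty connected open $O\subset B$. In particular $B\setminus\Gamma$ is dense and connected, and the simplices of $\Gamma$ have connected links.

The smooth fibres are isotopic, through totally real tori, to orbits in the sets $X_\sigma$ of the $n$-simplices. By (A2), the phase of $\Omega$ on such an orbit stays in a half-plane. So the Maslov class is zero, and the period of $\Omega$ is nonzero. The period is locally constant and changes sign with the orientation of the fibre. Hence the fibres, and therefore $B\setminus\Gamma$, can be oriented consistently.

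If some fibre had dimension less than $n$, then $\Omega$ would be exact on a neighbourhood of it. Such a neighbourhood contains smooth fibres, so this is impossible. This proves (i) and (ii).

Let $n=3$. The links of edges are circles, so the link $\Sigma$ of a vertex $b$ is a closed connected oriented surface. Suppose there are $c,c'\in H^1(\Sigma,\R)$ with $c\cup c'\neq0$. Let $O$ be the preimage of the open star of $b$, and let $F=f^{-1}(b)$. Since $\dim F=3$, Alexander duality gives $H^2(O,O\setminus F)=0$. So the pullbacks of $c$ and $c'$ to $O\setminus F$ extend to $O$.

It follows that $f^*(c\cup c')\cup[\Omega]$ vanishes on the boundary of a compact smooth neighbourhood of $F$ in $O$. On the other hand, represent $c\cup c'$ by a 2-form supported inside one triangle of $\Sigma$, and integrate along the fibres. The value is $\pm\int_\Sigma c\cup c'$ times the period of $\Omega$, which is nonzero. This contradiction shows that $\Sigma$ is a sphere, so $B$ is a 3-manifold.

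Since the fibres are connected, $\pi_1(X)\to\pi_1(B)$ is onto. If $X$ is simply connected, then $B\cong S^3$ by the Poincar\'e conjecture.
\end{pf}

\section{SYZ mirror construction for Calabi-Yau hypersurfaces}

For hypersurfaces we take the adapted sections to be monomials, chosen so that the singular locus is symmetric in $X$ and its mirror.

Let $M,N$ be dual lattices of rank $n+1$. Let $\Delta\subset M_\R$ and $\Delta^\vee=\{x:\langle\Delta,x\rangle\leq1\}$ be reflexive polytopes. Take lattice triangulations ${\cal S}$ of $\partial\Delta$ and ${\cal T}$ of $\partial\Delta^\vee$, with vertices denoted by $m$ and $e$ respectively. Let
\[
P=\{p:\ell_e(p):=v_e-\langle p,e\rangle\geq0\},\qquad P^\vee=\{x:\langle m,x\rangle\leq w_m\}
\]
be any lattice polytopes whose normal fans are the fans over ${\cal T}$ and ${\cal S}$.

Let $X$ and $Y$ be smooth anticanonical hypersurfaces in the toric varieties of $P$ and $P^\vee$, disjoint from their singular loci. For $n=3$ the general hypersurfaces have this property when the triangulations use all boundary lattice points \cite{Bat}. Give $X$ and $Y$ K\"ahler forms in the classes of $P$ and $P^\vee$. Up to symplectomorphism they do not depend on the defining equations.

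\subsection{Duality map of the two polytopes}

Write $F_\tau$ for the face of $P$ dual to $\tau\in{\cal T}$. For $p\in\partial P$ put
\[
h_m(p)=-w_m+\sum_e(1-\langle m,e\rangle)\log\ell_e(p)\in[-\infty,\infty),
\]
with the convention $0\cdot\log0=0$. For a set $\sigma$ of vertices of ${\cal S}$, let $E(\sigma,\tau)$ be the set of $p\in F_\tau$ at which $h_m(p)$ is maximal for all $m\in\sigma$.

\begin{lm}\label{cells}
The set $E(\sigma,\tau)$ is nonempty exactly when $\sigma\in{\cal S}$ and $\langle\sigma,\tau\rangle=1$. These sets form a regular cell decomposition of $\partial P$. The cell $E(\sigma,\tau)$ has dimension $n-\dim\sigma-\dim\tau$, and its faces are the cells $E(\sigma',\tau')$ with $\sigma'\supset\sigma$ and $\tau'\supset\tau$.
\end{lm}
\begin{pf}
On the relative interior of $F_\tau$, the function $h_m$ is finite exactly when $\langle m,\tau\rangle=1$. Up to a common term it then equals $\langle m,x\rangle-w_m$, where $x=-\sum_{e\notin\tau}e\log\ell_e(p)$. The map $p\mapsto x$ is the gradient of $\sum(\ell_e\log\ell_e-\ell_e)$. It is a diffeomorphism from the open face onto $N_\R/{\rm span}\,\tau$.

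The heights $w_m$ induce the triangulation ${\cal S}$ on the face of $\Delta$ dual to $\tau$. So the set of $x$ where the maximum is attained exactly on $\sigma$ is nonempty precisely for the simplices $\sigma$ of that face. It is then a relatively open convex polyhedron of codimension $\dim\sigma$.

The differences of the $h_m$, $m\in\sigma$, have independent differentials on every open face that $E(\sigma,\tau)$ meets. Since $P$ is simple, $E(\sigma,\tau)$ is a compact manifold with corners. It has the stated faces, and its interior is a Euclidean space. Its boundary is then a homotopy sphere. So $E(\sigma,\tau)$ is a ball, by the topological Poincar\'e and Schoenflies theorems.
\end{pf}

Let $D$ be the union of the cells with $\dim\sigma\geq1$ and $\dim\tau\geq1$. It has codimension 2. The same construction on $\partial P^\vee$ gives a cell decomposition indexed by the same pairs $(\sigma,\tau)$, and a subcomplex $D^\vee$. Regular cell complexes with isomorphic face posets are homeomorphic. So there is a cell-preserving homeomorphism
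\[
\phi:\partial P^\vee\to\partial P,\qquad\phi(D^\vee)=D.
\]

\begin{lm}\label{convex}
There are a rational convex piecewise linear function $c$ on $P$, and sets $G_m$ covering $P$ which are unions of faces of its domains of linearity, such that:

(i) Some face-preserving homeomorphism of $\partial P$ carries the set where $h_m$ is maximal onto $G_m\cap\partial P$, for all $m$.

(ii) The slope $x$ of $c$ on a maximal domain of linearity in $G_m$ satisfies
\begin{equation}\label{slope}
\langle m,x\rangle-w_m>\langle m',x\rangle-w_{m'}\qquad(m'\neq m).
\end{equation}
\end{lm}
\begin{pf}
Take rational numbers $0<\epsilon\ll\eta\ll1$. Approximate the strictly convex function $\sum_e(\ell_e+\eta)(\log(\ell_e+\eta)-1)$ near $P$ by a rational convex piecewise linear function $k$, with error much smaller than $\epsilon$ in Lipschitz norm. We may assume that $k$ is not affine on any segment $[p+\epsilon m,p+\epsilon m']$. Put
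\[
c(p)=\max_m\,\big(k(p+\epsilon m)-\epsilon w_m\big),
\]
and let $G_m$ be the set where $m$ attains the maximum. Where a convex function touches an affine function from below on a polytope, it does so along a union of faces. So $G_m$ has the required form. On a maximal domain in $G_m$, with slope $x$, we have
\[
k(p+\epsilon m)-\epsilon w_m\geq k(p+\epsilon m')-\epsilon w_{m'}>k(p+\epsilon m)+\epsilon\langle m'-m,x\rangle-\epsilon w_{m'}.
\]
This is (ii).

For (i), note that $G_m$ is the set where the function
\[
h'_m(p)=\epsilon^{-1}\big(k(p+\epsilon m)-k(p)\big)-w_m+\textstyle\sum_e\log(\ell_e(p)+\eta)
\]
is maximal. By our choices, $e^{h'_m}$ is uniformly close to $e^{h_m}$. Also $h'_m-h_m$ is small in Lipschitz norm on any fixed compact set where $h_m$ is finite.

By the transversality in Lemma \ref{cells}, there are $r>0$ and smooth vector fields $\zeta_m$, tangent to all faces, such that $\zeta_m(h_{m'}-h_{m''})=\delta_{mm'}-\delta_{mm''}$ wherever $h_{m'}$ and $h_{m''}$ are within $3r$ of the maximum. Let $\chi_m$ be a cutoff function equal to 1 where $h_m$ is within $r$ of the maximum, and supported where it is within $2r$. Let $\Phi^a$ be the time one flow of $\sum a_m\zeta_m$. By the contraction principle, the equations
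\[
a_m=-\chi_m(p)\,(h'_m-h_m)(\Phi^a(p))
\]
have a solution $a(p)$ which is small in Lipschitz norm.

So $H(p)=\Phi^{a(p)}(p)$ is a face-preserving homeomorphism. If $h_m$ and $h_{m'}$ are within $r$ of the maximum at $p$, then $(h'_m-h'_{m'})(H(p))=(h_m-h_{m'})(p)$. The other indices are maximal neither at $p$ nor at $H(p)$. This proves (i).
\end{pf}

From now on we transport the cells, $D$ and $\phi$ by this homeomorphism and by its analogue for $P^\vee$. Interiors are taken in $\partial P$. The set $G_m$ meets the facet $F_e$ only if $\langle m,e\rangle=1$. The complement of $D$ is the union of the interiors of the facets $F_e$ and of the sets $G_m\cap\partial P$.

\subsection{Adapted monomials}

Perturb generically the values of $c$ at the vertices $p$ of its domains of linearity, obtaining numbers $c_p$. They define a regular triangulation of $P$ in which $D$ and all $G_m$ are subcomplexes. Each maximal simplex $A$ lies in one $G_m$, and its slope $x_A$ satisfies (\ref{slope}).

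Choose an integer $k$ with all $kp\in M$, and a large integer $\lambda$. For general coefficients $\gamma_m$ and small $t>0$ we take
\[
X=\Big\{\sum_m\gamma_mt^{w_m+\lambda}z^m=1\Big\},\qquad\theta_p=t^{kc_p}z^{kp}.
\]
Here $X$ is closed up in the toric variety, and $\Omega$ is the usual residue form. Lemma \ref{generic} gives (A1).

Put $x=\log|z|/|\log t|$. For small $t$, each set $I(z)$ spans a simplex of the triangulation. The points of the open torus with $I(z)\supset\rho$ have $x$ within $O(1/|\log t|)$ of the dual cell
\[
{\rm conv}\{x_A:A\supset\rho\}+{\rm cone}(\tau).
\]
Here $F_\tau$ is the smallest face containing $\rho$, and the cone is zero if $\rho\not\subset\partial P$. As $\lambda$ is large, all terms in the sum defining $X$ are $O(t)$ near the convex hull of all the $x_A$. So only simplices of $\partial P$ occur on $X$. A simplex $\rho\subset\partial P$ not contained in $D$ falls under at least one of two cases.

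\step{Case (a): the relative interior of $\rho$ lies in the interior of $F_e$.}

We work in the chart $\C\times O_e$, where $O_e$ is the torus orbit of $F_e$, with coordinate $s$ on the first factor. Near the dual cell, the terms with $\langle m,e\rangle\leq0$ are $O(t)$. So the equation of $X$ takes the form $s(1+O(t))=g$, where $g$ is a function on $O_e$.

Since $\lambda$ is large, Rouch\'e's theorem gives exactly one solution $s$ in this region over each point of $O_e$. It lies so close to $O_e$ that all indices in $I(z)$ belong to $F_e$. The ratios of the corresponding sections are functions on $O_e$. So the projection identifies $\{\supp\nu\supset\rho\}\subset X$ biholomorphically with a connected subset of $O_e$ that is invariant under the compact torus. We let this torus act. Its lattice is $N/\Z e$.

\step{Case (b): the relative interior of $\rho$ lies in the interior of $G_m\cap\partial P$.}

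All $A\supset\rho$ lie in $G_m$, and $\langle m,\tau\rangle=1$. By (\ref{slope}), near the dual cell the $m$-th term exceeds the other terms of the sum by a negative power of $t$. So this part of $X$ lies in the open torus and has bounded $x$. In logarithmic coordinates it is $C^\infty$-close to the coset
\[
H_m=\{\zeta=0\},\qquad\zeta=\log(\gamma_mt^{w_m+\lambda}z^m).
\]

Choose a partition of unity $(\chi_e)$ on $X$, given by fixed functions of the differences $y_p-y_{p'}$, such that on the support of $\chi_e$ all $p$ with $y_p\geq\max y-5$ lie in $F_e$. This is possible because $I(z)$ always spans a simplex of $\partial P$. Define
\[
{\rm pr}(z)=z\cdot\exp\Big(-\zeta(z)\sum_e\chi_e(z)\,e\Big).
\]
Only vertices $e$ with $\rho\subset F_e$ occur here. They satisfy $\langle m,e\rangle=1$, so ${\rm pr}(z)\in H_m$.

The map ${\rm pr}$ is $C^1$-close to the identity. It preserves the ratios of those $\theta_p$ with $y_p\geq\max y-5$, so it preserves $\nu$. It therefore maps $\{\supp\nu\supset\rho\}\subset X$ diffeomorphically onto the corresponding connected subset of $H_m$. We pull back the action of the compact torus of $H_m$. Its lattice is $m^\perp\cap N$.

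\smallskip
When both cases apply, only one $e$ occurs in ${\rm pr}$. The two actions then agree under the natural isomorphism
\begin{equation}\label{glue}
m^\perp\cap N\longrightarrow N/\Z e.
\end{equation}
This proves (T1). For an $n$-simplex, the description in case (b) shows that $\Omega/\dlog z_I$ is close to a nonzero constant. So (A2) holds.

We next identify $B$. Each simplex of $\partial P$ of dimension $n$ or $n-1$ occurs exactly once in $B$, by the connectedness found above. Every simplex of $B$ is a face of an $n$-simplex, by the density argument in section 5.4. Two $n$-simplices of $\partial P$ with a common face are joined through $(n-1)$-simplices containing that face. Hence $B=\partial P$.

Up to scale and translation, $a_\rho$ is the inclusion of the star of $\rho$ in $F_e$ in case (a). In case (b) it is the projection to $M_\R/\R m$. This projection is injective on the star, which lies in facets with $\langle m,e\rangle>0$. So (T2) holds.

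For (T3), apply $\max_{A_0|\log t|}$ to the functions $\log|z^p|^2$, where $p$ runs over the vertices of $kP$ and $A_0$ is a large constant. Let $\psi$ be a convex combination of this potential with a toric K\"ahler potential, the latter having very small weight. In case (a) the action is holomorphic, so the average of $dd^c\psi$ is K\"ahler.

In case (b), $x$ stays in a fixed bounded set. There the ambient form $|\log t|\,dd^c\psi$ is invariant under the compact torus. In logarithmic coordinates it is bounded, uniformly continuous and uniformly positive, independently of $t$. Our action is $C^1$-close to the ambient one, so the average is positive on all complex lines for small $t$. Thus we have a torus structure off $D$.

\subsection{Duality of the fibres}

\begin{pf}[Proof of Theorem \ref{dual}]
Theorem \ref{fib} gives $f:X\to\partial P$, which is smooth off $D$. Its local system is $N/\Z e$ on the interior of $F_e$ and $m^\perp\cap N$ on the interior of $G_m\cap\partial P$. These are glued by (\ref{glue}).

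Exchanging the two polytopes gives $f^\vee:Y\to\partial P^\vee$, which is smooth off $D^\vee$. Transported by $\phi$, its local system is $e^\perp\cap M$ on the interior of $F_e$ and $M/\Z m$ on the interior of $G_m\cap\partial P$. These are glued by the natural map $e^\perp\cap M\to M/\Z m$. The lattices are dual to the previous ones, and this map is the transpose of (\ref{glue}). So the two local systems are dual.

Finally, $D$ is the closure of the cells with $\sigma=\{m,m'\}$ and $\tau=\{e,e'\}$. Composing four maps (\ref{glue}) and their inverses, we find that the monodromy around such a cell is
\[
x\longmapsto x+\langle m',x\rangle(e'-e),\qquad x\in m^\perp\cap N.
\]
This is not the identity. So $D$ is exactly the singular locus of $f$, and by duality $D^\vee$ is that of $f^\vee$.
\end{pf}

\section{Relation to the precise SYZ conjecture}

The precise SYZ conjecture in \cite{R} asks for a special Lagrangian fibration of a Calabi-Yau threefold over $S^3$, singular over a graph. Theorem \ref{main} gives a Lagrangian fibration of this form for every simply connected threefold with a polarized maximal degeneration. Theorem \ref{dual} extends the duality theorem of \cite{R}, for rational K\"ahler classes, to all dimensions.

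Several things are not proved here. The fibres are not claimed to be special, and Joyce \cite{J} has argued that a generic special Lagrangian fibration should have singular locus of codimension 1. The map $f$ is only continuous over $\Gamma$. The singular fibres are isotropic and rectifiable, but we do not show that they are stratified as in \cite{EM}, nor do we recover the explicit types I, II, III of \cite{R}. In Theorem \ref{main} we do not identify $B$ with the essential skeleton, and we do not construct a section or a mirror.

\end{document}
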